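\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\n}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textsc{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diag}{diag}

\title[Minimizers of every Hopf degree]{Minimizing $3$-harmonic maps of every Hopf degree and the density of minimizing classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

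\begin{abstract}
We ask which homotopy classes of maps from $\Sp^n$ to a closed manifold contain a minimizer of the conformally invariant $W^{s,n/s}$ energy. Rivi\`ere for $\pi_3(\Sp^2)$, and Detaille, Grzela and Mazowiecka in general, found infinitely many such classes when the least energy grows sublinearly. We strengthen this in three ways.

First, \emph{every} class of $\pi_3(\Sp^2)$ contains a minimizer of the $3$-energy. The same holds for the fractional energies with $s$ in an interval $(s_0,1)$ that does not depend on the class. Second, for all $s\in(0,1]$, a positive proportion of the degrees is realized by minimizers, both for maps $\Sp^{4j-1}\to\Sp^{2j}$ and for maps $\Sp^{2k+1}\to\CP^k$. Third, for any simply connected target, the least energies for different values of $s$ are comparable. Hence sublinear growth for one $s$ gives infinitely many minimizing classes for every $s$, and the sharp fractional estimate of the Hopf invariant holds for all $0<s<1$.
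\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$ and let $\n\subset\R^\nu$ be a closed, simply connected Riemannian manifold. For $u\colon\Sp^n\to\n$, $s\in(0,1)$ and $p=n/s$, set
\[
E_1(u)=\int_{\Sp^n}|\nabla u|^n,\qquad
E_s(u)=(p-n)\int_{\Sp^n}\int_{\Sp^n}\frac{|u(x)-u(y)|^p}{|x-y|^{2n}}\,\dd x\,\dd y .
\]
The factor $p-n$ does not affect minimizers and keeps $E_s$ bounded as $s\to1$. Maps of finite energy have a homotopy class \cite{BN}, and for $\alpha\in\pi_n(\n)$ and $s\in(0,1]$ we write
\[
\#_s\alpha=\inf\{E_s(u): u\in W^{s,n/s}(\Sp^n,\n),\ [u]=\alpha\}.
\]
Given a homomorphism $\deg\colon\pi_n(\n)\to\R$, we let $\#_sd$ be the infimum of $\#_s\alpha$ over the classes with $\deg\alpha=d$.

Because of bubbling, these infima need not be attained. For instance, when $\n=\Sp^n$, $n\ge3$ and $s=1$, only the degrees $0$ and $\pm1$ have minimizers. The theory started by Sacks and Uhlenbeck \cite{SU,DK,MS1} provides minimizers in a generating set of $\pi_n(\n)$. Rivi\`ere \cite{R} showed that infinitely many classes of $\pi_3(\Sp^2)$ contain a minimizer of $E_1$, and Detaille, Grzela and Mazowiecka turned his argument into a general principle.

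\begin{theorem}[{\cite[Theorem 1.4]{DGM}}]\label{th:DGM}
Let $s\in(0,1]$. If $\#_sd_j/d_j\to0$ along some sequence $d_j\to\infty$ of values of $\deg$, then $E_s$ has a minimizer in infinitely many classes of $\pi_n(\n)$.
\end{theorem}

They verified the hypothesis for two families of targets, which we describe together:
\begin{equation}\label{eq:pairs}
\begin{gathered}
\n=\Sp^m\ \text{ with $m$ even and }k=1,\qquad\text{or}\qquad \n=\CP^k\ \text{ and }m=2;\\
\ell=km=\dim\n,\qquad n=\ell+m-1 .
\end{gathered}
\end{equation}
Here a closed form $\omega$ representing a generator of $H^m(\n;\Z)$ defines the invariant
\[
\deg u=\int_{\Sp^n}\eta\wedge(\dd\eta)^k,\qquad \dd\eta=u^*\omega ,
\]
which for spheres is the Hopf degree. It has finite kernel, and its image is $\Z$ or $2\Z$. We call the elements of the image \emph{admissible}.

Theorem~\ref{th:DGM} does not locate the minimizing classes, and its proof is compatible with their degrees being as sparse as the powers of $2$. Few individual classes have been settled. For $E_1$ on $\pi_3(\Sp^2)$, Wang and Zhang \cite{WZ} proved that the Hopf map is a minimizer. Their sharp inequality was combined with explicit competitors in \cite{DGM} to obtain minimizers for $|d|\le6$. As far as we know, no further degree has been treated.

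Our first theorem settles the existence problem for $\pi_3(\Sp^2)$.

\begin{theorem}\label{th:all}
Consider maps from $\Sp^3$ to the round sphere $\Sp^2$. There are $s_0<1$ and $c>0$ such that, for every $s\in(s_0,1]$,
\begin{equation}\label{eq:strict}
\#_s(a+b)\le\#_sa+\#_sb-c\qquad\text{for all }a,b\in\Z\setminus\{0\}.
\end{equation}
For these $s$, and in particular for the $3$-energy, every class of $\pi_3(\Sp^2)$ contains a minimizer of $E_s$.
\end{theorem}

For both families in \eqref{eq:pairs} and all $s$, we replace ``infinitely many'' by a positive proportion.

\begin{theorem}\label{th:density}
In the setting \eqref{eq:pairs}, let $s\in(0,1]$ and let $\mathcal A_s$ be the set of admissible $d$ for which $\#_sd$ is attained. Then
\[
\liminf_{D\to\infty}\frac{\card(\mathcal A_s\cap[1,D])}{D}>0 .
\]
\end{theorem}

The third theorem concerns arbitrary targets.

\begin{theorem}\label{th:compare}
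For every $s\in(0,1)$ there is $C=C(n,s,\n)$ such that
\[
C^{-1}\#_1\alpha\le\#_s\alpha\le C\,\#_1\alpha\qquad\text{for all }\alpha\in\pi_n(\n).
\]
\end{theorem}

The upper bound is the Gagliardo--Nirenberg inequality; the lower bound is the new part. It follows at once that the hypothesis of Theorem~\ref{th:DGM} does not depend on $s$.

\begin{corollary}
If the hypothesis of Theorem~\ref{th:DGM} holds for one $s\in(0,1]$, then its conclusion holds for every $s\in(0,1]$.
\end{corollary}

It also follows that any estimate $|\deg u|\lesssim E_1(u)^\gamma$, such as those of Hardt and Rivi\`ere \cite{HR}, remains true with $E_s$ in place of $E_1$. In the setting \eqref{eq:pairs}, this estimate is classical with $\gamma=\frac{n+1}n$, and $\#_sd\lesssim|d|^{n/(n+1)}$ by \cite[Theorems 4.1 and 5.1]{DGM}. We therefore obtain the following.

\begin{corollary}\label{cor:growth}
In the setting \eqref{eq:pairs}, $|\deg u|\lesssim E_s(u)^{\frac{n+1}{n}}$ for every $s\in(0,1]$, and $\#_sd\simeq|d|^{\frac n{n+1}}$ for all admissible $d$.
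\end{corollary}

For the Hopf degree, Schikorra and Van Schaftingen \cite{SVS} proved this when $s\ge\frac n{n+1}$; see \cite{PS} for other invariants. The remaining range is recorded as an open problem in \cite[Section 4.2]{DGM}.

To prove \eqref{eq:strict}, we remove a small ball from each of two maps and join them by a neck that costs less than the two balls. Gaining energy by gluing at a point where the gradient does not vanish goes back, in dimension two, to Brezis and Coron \cite{BC} and Jost \cite{J}; the connected sums of Bauer and Kuwert \cite{BK} are in the same spirit. In dimension three the neck problem is nonlinear. We solve it by comparison with a flat sector whose opening is less than $\pi$. For Theorem~\ref{th:density}, we change the degree of a given map cheaply, by inserting a thin tube that links many of its fibres. For Theorem~\ref{th:compare}, we start from the extension by averages of Bourgain, Brezis and Mironescu \cite{BBM05}, in the hyperbolic form given to it by Van Schaftingen \cite{VS}.

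Our $s_0$ is not explicit. We do not decide whether every class has a minimizer for small $s$ or in higher dimensions.

\subsection{Outline of the paper}
Section~\ref{s:prelim} collects known facts and a smoothing lemma. Theorems~\ref{th:all}, \ref{th:compare} and~\ref{th:density} are proved, in this order, in Sections~\ref{s:all}, \ref{s:compare} and~\ref{s:density}. The neck and a deformation into general position are constructed in Appendix~\ref{a:explicit}.

\subsection*{Notation}
Unless stated otherwise, the constants $c$, $C$ and those implied by $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $n$, $s$ and $\n$. The closed $r$-neighbourhood of $\n$ is $\n_r$. We fix $r_0>0$ such that the nearest point projection $\Pi$ onto $\n$ is smooth near $\n_{2r_0}$.

\section{Preliminaries}\label{s:prelim}

\subsection{Least energies}
We identify $\Sp^n$ with $\R^n\cup\{\infty\}$; the energies keep their form on $\R^n$. A map into $\n$ is \emph{regular} if it is smooth and constant outside a compact set. Regular maps are dense in each homotopy class (use \cite{BN} and a cut-off at $\infty$), so they suffice to compute $\#_s\alpha$.

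A reflection of the domain gives $\#_s(-\alpha)=\#_s\alpha$. By \cite[Theorem 1.2]{VS},
\begin{equation}\label{eq:subadd}
\#_s(\alpha+\alpha')\le\#_s\alpha+\#_s\alpha' .
\end{equation}
We use the energy identity in the form stated in \cite[Theorem 1.3]{DGM}; it comes from \cite{DK} for $s=1$ and from \cite{MS1,MS2} for $s<1$.

\begin{theorem}[Energy identity]\label{th:identity}
For $s\in(0,1]$, every nonzero $\alpha\in\pi_n(\n)$ is a finite sum of nonzero classes $\alpha_i$ such that $\#_s\alpha=\sum_i\#_s\alpha_i$ and each $\#_s\alpha_i$ is attained.
\end{theorem}

For $f\colon\R^n\to\R^\nu$, let $\mu_f$ be the measure with density
\[
e_f(x)=|\nabla f(x)|^n\quad(s=1),\qquad e_f(x)=(p-n)\int_{\R^n}\frac{|f(x)-f(y)|^p}{|x-y|^{2n}}\,\dd y\quad(s<1).
\]
It has total mass $E_s(f)$, is convex in $f$, and is covariant under M\"obius transformations. The Gagliardo--Nirenberg inequality (see \cite{BM}) reads
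\begin{equation}\label{eq:GN}
E_s(f)\lesssim\|f\|_\infty^{p-n}E_1(f).
\end{equation}

\subsection{Extension by averages}
Fix a radial, radially nonincreasing $\varphi\in C_c^\infty(B_1)$ with integral one. For a regular map $u$ and $t\ge0$, put
\[
U(x,t)=\int u(x+tz)\varphi(z)\,\dd z .
\]
This map is smooth on $\R^n\times[0,\infty)$ and continuous at $\infty$. It satisfies $|\nabla U|\le\Lambda/t$ with $\Lambda=\Lambda(n,\n)$.

\begin{lemma}\label{le:ext}
There is $\eps_0>0$ such that every regular $u$ has the following properties.
\begin{enumerate}
\item If $\mu_u(B(x,t))\le\eps_0$, then $U(x,t)\in\n_{r_0}$. In particular, $[u]\ne0$ implies $E_s(u)>\eps_0$.
\item Let $\sigma\ge0$ be bounded and $\frac12$-Lipschitz, with $\mu_u(B(x,\sigma(x)))\le\eps_0$ for all $x$. Then $u^\sigma(x)=\Pi(U(x,\sigma(x)))$ is homotopic to $u$, equals $u$ where $\sigma=0$, and satisfies $|\nabla u^\sigma|\le C/\sigma$. For every Borel set $A$,
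\[
\mu_{u^\sigma}(A)\le C\mu_u\Bigl(\bigcup_{x\in A}\overline B(x,\sigma(x))\Bigr).
\]
\item There is $h\ge0$ with $\int h^n\lesssim E_s(u)$ such that $U(x,t)\in\n_{r_0}$ whenever $t\,h(x)<1$.
\end{enumerate}
In (1) and (2), $\eps_0$ and $C$ can be chosen independent of $s\in[\frac n{n+1},1]$.
\end{lemma}

\begin{proof}
Part (1) follows from the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\dist(U(x,t),\n)^p\lesssim\fint_{B(x,t)}\fint_{B(x,t)}|u(y)-u(z)|^p\,\dd y\,\dd z\lesssim\mu_u(B(x,t)).
\end{equation}
Its uniformity as $s\to1$ is due to \cite{BBM02}, and we recall the reason. Scale to the unit ball $B$ and let
\[
G(r)=r^{-p}\int_{\Sp^{n-1}}\int_{B\cap(B-r\xi)}|u(y+r\xi)-u(y)|^p\,\dd y\,\dd\xi .
\]
Subdividing segments gives $G(r)\le G(r/j)$ for all integers $j\ge1$. Hence $\fint_0^2G\le2\fint_0^\rho G$ for $\rho\le2$. If $0<p-n\le1$, the weight $r^{p-n-1}$ is nonincreasing, so $\fint_0^2G\le2(p-n)\int_0^2G(r)r^{p-n-1}\dd r\le2\mu_u(B)$.

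In (2), the homotopy is $u^{t\sigma}$, $0\le t\le1$. For $|z|\le1$, the map $x\mapsto x+\sigma(x)z$ is bi-Lipschitz with constants $\frac12$ and $\frac32$. Jensen's inequality and a change of variables give the bound on $\mu_{u^\sigma}$.

Part (3) is an observation of \cite{BBM05}. If $s<1$, then $|U(x,t)-u(x)|^p\lesssim t^ne_u(x)$, and we take $h=Ce_u^{1/n}$. If $s=1$, we take the function $h$ obtained for $s=\frac12$ and use \eqref{eq:GN}.
\end{proof}

\section{Proof of Theorem \ref{th:all}}\label{s:all}

In this section $n=3$ and $\n=\Sp^2$. Two integrands occur:
\begin{equation}\label{eq:W}
W(G)=|G|^3\qquad\text{and}\qquad W(G)=\int_{\Sp^2}|G\xi|^3\,\dd\xi .
\end{equation}
The first is that of $E_1$, and the second appears in the limit of $E_s$ as $s\to1$. Both define conformally invariant integrals. Let
\[
\mathcal D=\{\diag(\lambda_1,\lambda_2,0):\lambda_1\ge\lambda_2\ge0,\ \lambda_1>0\}.
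\]
The following proposition is proved in Appendix~\ref{a:neck}.

\begin{proposition}\label{pr:neck}
Let $W$ be either integrand in \eqref{eq:W} and let $A,A'\in\mathcal D$. There are $\lambda>0$, $T\ge0$ and a smooth path $M\colon[0,T]\to\mathcal D$ from $A$ to $\lambda A'$ such that $H(t,\theta)=M(t)\theta$ satisfies
\[
\int_{[0,T]\times\Sp^2}W(\nabla H)<|B_1|\bigl(W(A)+W(\lambda A')\bigr).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:all}]
Existence follows from \eqref{eq:strict}. Indeed, if the decomposition $d=\sum d_i$ in Theorem~\ref{th:identity} had two or more terms, then \eqref{eq:subadd} and \eqref{eq:strict} would give $\#_sd\le\sum\#_sd_i-c$.

Suppose that there are no $s_0$ and $c$ for which \eqref{eq:strict} holds. Then we find $s_j\to1$ and regular maps $u_j,v_j$ of degrees $a_j,b_j\ne0$ such that
\begin{equation}\label{eq:contra}
E(u_j)\le\#a_j+\tfrac1j,\qquad E(v_j)\le\#b_j+\tfrac1j,\qquad \#(a_j+b_j)\ge\#a_j+\#b_j-\tfrac1j ,
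\end{equation}
where the index $s_j$ is omitted. We may assume that $s_j=1$ for all $j$, or that $s_j<1$ for all $j$. Let $W$ be the corresponding integrand in \eqref{eq:W}.

We use two elementary facts about uniformly bounded maps $f_j$ and a compact set $K$; compare \cite{BBM01}.
\begin{itemize}
\item[(a)] If $s_j<1$, the pairs $(x,y)$ with one point in $K$ and $|x-y|\ge\rho>0$ contribute $o(1)$ to $E(f_j)$. So do the pairs separated by a fixed sphere near which the $f_j$ are uniformly Lipschitz. In both cases the double integral is bounded, while $p-3\to0$.
\item[(b)] If $f_j\to f$ in the Lipschitz norm near $K$, then $\mu_{f_j}(K)\to\int_KW(\nabla f)$. Indeed, polar coordinates show that $e_{f_j}$ is bounded on $K$ and tends to $W(\nabla f)$ wherever $f$ is differentiable.
\end{itemize}

\step{Step 1. A limit map.}
Since $E(u_j)>\eps_0$, after a translation and a dilation we have
\[
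\sup_x\mu_{u_j}(B(x,1))=\mu_{u_j}(B_1)=\eps_0 .
\]
Along a subsequence, $\mu_{u_j}\rightharpoonup\mu$ as Radon measures and $u_j\rightharpoonup u$ weakly$^*$ in $L^\infty$. For each $t>0$, the averages $U_j(\cdot,t)$ converge to the average $U(\cdot,t)$ of $u$ in $C^\infty_{\rm loc}$.

Write $\varphi_t=t^{-3}\varphi(\cdot/t)$. Jensen's inequality gives $\mu_{U_j(\cdot,t)}\le\varphi_t*\mu_{u_j}$, so $W(\nabla U(\cdot,t))\le\varphi_t*\mu$ by (b). Letting $t\to0$, we obtain
\[
u\in W^{1,3}_{\rm loc}\qquad\text{and}\qquad W(\nabla u)\,\dd x\le\mu .
\]
By \eqref{eq:poincare}, $\dist(U(x,t),\Sp^2)^3\lesssim\mu(\overline B(x,t))$. Hence $u\in\Sp^2$ almost everywhere.

\step{Step 2. The limit is not constant.}
Fix $r>0$, a small $t>0$ and a common centre for the balls below. Let $\sigma=\min\{t,\frac12\dist(\cdot,\R^3\setminus B_r)\}$. We claim that
\begin{equation}\label{eq:replace}
\limsup_{j\to\infty}\bigl(E(u_j^\sigma)-E(u_j)\bigr)\le\int_{B_{r-3t}}W\bigl(\nabla(\Pi\circ U(\cdot,t))\bigr)-\mu(B_r)+C\mu(\overline B_{r+t}\setminus B_{r-4t}).
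\end{equation}
To see this, split $\mu_{u_j^\sigma}$ into three parts. On $\overline B_{r-3t}$, apply (b). On $B_{r+t}\setminus\overline B_{r-3t}$, apply Lemma~\ref{le:ext}(2). Outside $B_{r+t}$, the masses of $\mu_{u_j^\sigma}$ and $\mu_{u_j}$ differ by $o(1)$, by (a). Since $\liminf\mu_{u_j}(B_{r+t})\ge\mu(B_r)$, the claim follows.

If $u$ were constant, we would take the centre $0$, a radius $r>1$ with $\mu(\partial B_r)=0$, and $t$ small. The right-hand side of \eqref{eq:replace} would then be at most $-\eps_0/2$, contradicting \eqref{eq:contra}.

\step{Step 3. Creating a linear piece.}
Since $u$ is not constant, there is a point $x_0$ with $u(x_0)\in\Sp^2$ and the following two properties. The map $u$ is differentiable at $x_0$ in the $L^1$ sense, with a nonzero differential $A$ tangent to $\Sp^2$. The density $\Theta_0=\lim_{r\to0}\mu(B(x_0,r))/|B_r|$ exists and satisfies $W(A)\le\Theta_0<\infty$.

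All isometries of $\Sp^2$ preserve the Hopf degree, and so do orientation-preserving motions of $\R^3$. By the singular value decomposition, we may thus assume that $x_0=0$, $u(0)=e_3$ and $A\in\mathcal D$. The motion of $\R^3$ can be chosen to preserve orientation because $A$ has a kernel.

Fix $\eta\in(0,\frac14)$. For small $\delta>0$, define $\sigma$ as in Step 2 with $r=4\delta$ and $t=\eta\delta$. As $\delta\to0$,
\[
\delta^{-1}\bigl(U(\delta x,\eta\delta)-e_3\bigr)\to Ax\qquad\text{in }C^1_{\rm loc}.
\]
Take a cut-off function $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and set
\[
\tilde u_j(x)=\Pi\Bigl(\chi(x/\delta)(e_3+Ax)+(1-\chi(x/\delta))\,U_j(x,\sigma(x))\Bigr).
\]
For small $\delta$ and large $j$, this map is homotopic to $u_j$, and it equals $\Pi(e_3+Ax)$ on $B_{2\delta}$. The proof of \eqref{eq:replace} applies to it, with the integral replaced by $|B_{r-3t}|W(A)+o(\delta^3)$. As $W(A)\le\Theta_0$, we get
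\begin{equation}\label{eq:linear}
\limsup_{j\to\infty}\bigl(E(\tilde u_j)-E(u_j)\bigr)\le C\Theta_0\eta\delta^3+o(\delta^3).
\end{equation}

The same reasoning for $v_j$ produces a matrix $A'\in\mathcal D$. After a fixed dilation of the maps $v_j$, Proposition~\ref{pr:neck} holds for $A,A'$ with $\lambda=1$. We then define $\tilde v_j$ in the same way, and it satisfies \eqref{eq:linear} with its own density $\Theta_0'$.

\step{Step 4. Gluing.}
Let $M$ and $T$ be given by Proposition~\ref{pr:neck}, and let $c_0>0$ be the difference between the two sides of its inequality. The map
\[
\iota(x)=\delta^2e^{-T}\,\frac{(x_1,x_2,-x_3)}{|x|^2}
\]
is an orientation-preserving M\"obius involution. Define
\[
w_j(x)=\begin{cases}
\tilde u_j(x)&\text{if }|x|\ge\delta,\\
\Pi(e_3+\delta M(t)\theta)&\text{if }x=\delta e^{-t}\theta,\ t\in[0,T],\ \theta\in\Sp^2,\\
\tilde v_j(\iota(x))&\text{if }|x|\le\delta e^{-T}.
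\end{cases}
\]
The pieces match because $A'e_3=0$. Near the neck $\{\delta e^{-T}\le|x|\le\delta\}$, the map $w_j$ is Lipschitz and independent of $j$.

The images of the neck and of the two removed balls lie in the northern hemisphere. Compose $w_j$ with a degree one map of $\Sp^2$ that collapses this hemisphere to $e_3$. The result is the usual representative of $[\tilde u_j]+[\tilde v_j\circ\iota]$, so $\deg w_j=a_j+b_j$.

By (a) and (b), as $j\to\infty$,
\[
\mu_{w_j}(\{|x|>\delta\})\le E(\tilde u_j)-\int_{B_\delta}W\bigl(\nabla(\Pi(e_3+Ax))\bigr)+o(1).
\]
The same argument for $w_j\circ\iota$ bounds $\mu_{w_j}(\{|x|<\delta e^{-T}\})$. On the neck we use (b) and the conformal invariance of $\int W$. Since $\dd\Pi(e_3)$ is the identity on $\R^2\times\{0\}$, adding the three terms and using \eqref{eq:linear} gives
\[
\limsup_{j\to\infty}\bigl(E(w_j)-E(u_j)-E(v_j)\bigr)\le\bigl(-c_0+C(\Theta_0+\Theta_0')\eta\bigr)\delta^3+o(\delta^3).
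\]
This is negative if we choose first $\eta$ and then $\delta$ small, which contradicts \eqref{eq:contra}.
\end{proof}

\section{Proof of Theorem \ref{th:compare}}\label{s:compare}

Let $\Hy$ be the hyperbolic space of dimension $n+1$, with sphere at infinity $\Sp^n$. A \emph{configuration} is a pair $(V,Q)$ of the following kind. The map $V\colon\Hy\cup\Sp^n\to\R^\nu$ is continuous, and $\Lambda$-Lipschitz on $\Hy$. The set $Q\subset\Hy$ is finite, and $V$ takes values in $\n_{2r_0}$ outside the closed hyperbolic unit balls centred at the points of $Q$. We write $[V]$ for the class of $\Pi\circ V|_{\Sp^n}$.

\begin{proposition}\label{pr:config}
Every configuration satisfies $\#_1[V]\le C(n,\n)\card Q$.
\end{proposition}

\begin{proof}
If $Q$ is empty, then $[V]=0$.

\step{Step 1. Splitting.}
Suppose that a totally geodesic hyperplane $P$ misses all the unit balls and has points of $Q$ on both sides. Let $\pi_\pm$ be the nearest point retractions onto the two half-spaces $H_\pm$ bounded by $P$. They are $1$-Lipschitz and extend continuously to $\Sp^n$. Thus $(V\circ\pi_\pm,Q\cap H_\pm)$ are configurations. Their classes are represented by the restrictions of $\Pi\circ V$ to the boundaries of the two half-balls, so they add up to $[V]$. By \eqref{eq:subadd} and induction on $\card Q$, we may assume that no such $P$ exists.

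\step{Step 2. A competitor.}
Use the ball model, with $0\in Q$, and let $|\cdot|$ be the Euclidean norm. For $x\in\Sp^n$, the function $z\mapsto\log|z-x|$ is $1$-Lipschitz on $\Hy$. Hence
\begin{equation}\label{eq:harnack}
e^{-1}|q-x|\le|z-x|\le e|q-x|\qquad\text{if }\dist_{\Hy}(z,q)\le1 .
\end{equation}
Put $\tau(x)=\min_{q\in Q}|x-q|\le1$. By \eqref{eq:harnack}, the segment from $x$ to $(1-\tau(x)/3)x$ misses the unit balls. So $v(x)=\Pi(V((1-\tau(x)/3)x))$ represents $[V]$, and $|\nabla v|\lesssim1/\tau$. It remains to prove that $\int_{\Sp^n}\tau^{-n}\lesssim\card Q$.

\step{Step 3. Counting scales.}
The count is the one that bounds the size of a compressed quadtree. Choose maximal Euclidean $2^{-j}$-separated subsets $Q_j$ of $Q$ with $Q_0\subset Q_1\subset\cdots$. Let $Q_j'=\{q\in Q_j:1-|q|\le2^{1-j}\}$. The Euclidean balls of radius $2^{1-j}$ centred in $Q_j'$ cover $\{\tau\le2^{-j}\}$, so
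\[
\int_{\Sp^n}\tau^{-n}\lesssim\sum_{j\ge0}\card Q_j' .
\]

Let $j\ge7$, $r=2^{-j}$, $q\in Q_j'$ and $x=q/|q|$. Consider the hyperplane $P$ orthogonal to the radius $[0,x)$ at $(1-16r)x$. It lies on the Euclidean sphere with diameter $[(1-16r)x,(1-16r)^{-1}x]$, so $16r\le|z-x|\le32r$ for $z\in P$. Since $P$ separates $q$ from $0$, it meets the unit ball around some $q'\in Q$. By \eqref{eq:harnack}, $5r<|q'-x|<87r$.

Pick $q''\in Q_j$ within distance $r$ of $q'$. Then $0<|q''-q|<2^7r$, so $q$ and $q''$ do not both belong to $Q_{j-7}$. Thus every point of $Q_j'$ is within $2^7r$ of $Q_j\setminus Q_{j-7}$. As $Q_j'$ is $r$-separated, $\card Q_j'\lesssim\card(Q_j\setminus Q_{j-7})$. The sum over $j\ge7$ is therefore $\lesssim\card Q$, and each of the first seven terms is at most $\card Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:compare}]
The upper bound is \eqref{eq:GN}. For the lower bound, let $u$ be a regular map in $\alpha$. Its extension $U$ is $\Lambda$-Lipschitz on the half-space model of $\Hy$. By Lemma~\ref{le:ext}(3), the set $Z=\{U\notin\n_{r_0}\}$ has hyperbolic volume at most
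\[
\int_{\R^n}\int_{1/h(x)}^\infty t^{-n-1}\,\dd t\,\dd x\lesssim E_s(u).
\]
As in \cite{VS}, take a maximal $1$-separated subset $Q$ of $\{U\notin\n_{2r_0}\}$. The open balls of radius $\min\{\frac12,r_0/\Lambda\}$ centred in $Q$ are disjoint and lie in $Z$, so $\card Q\lesssim E_s(u)$. Since $(U,Q)$ is a configuration, Proposition~\ref{pr:config} gives $\#_1\alpha\lesssim E_s(u)$.
\end{proof}

\section{Proof of Theorem \ref{th:density}}\label{s:density}

We work in the setting \eqref{eq:pairs}, fix $s\in(0,1]$, and write $\#=\#_s$. For a smooth, closed, compactly supported $m$-form $K$ on $\R^n$, let $\I(K)=\int\eta\wedge K^k$, where $\dd\eta=K$. This does not depend on $\eta$, and $\deg u=\I(u^*\omega)$. By the Hardy--Littlewood--Sobolev inequality, $\I$ is continuous for the $L^{n/m}$ norm. Since $m$ is even, an integration by parts gives
\begin{equation}\label{eq:variation}
\frac{\dd}{\dd t}\I(K_t)=(k+1)\int\lambda_t\wedge K_t^k\qquad\text{if }\partial_tK_t=\dd\lambda_t .
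\end{equation}

\subsection{A substitute for the pullback form}
The energy $E_s(u)$ does not control the size of $u^*\omega$ when $s<1$. We replace this form by one that it does control.

\begin{lemma}\label{le:beta}
To each regular $u$ one can associate a smooth, closed, compactly supported $m$-form $\beta$, compatibly with translations and dilations, such that
\[
|\beta|\lesssim h^m\qquad\text{and}\qquad|\deg u-\I(\beta)|\lesssim E_s(u),
\]
with $h$ as in Lemma~\ref{le:ext}(3). If $\sigma>0$ is smooth and as in Lemma~\ref{le:ext}(2), then for every oriented $\ell$-dimensional disc $D$,
\begin{equation}\label{eq:flux}
\Bigl|\int_D\beta^k-\int_D(u^\sigma)^*\omega^k\Bigr|\lesssim\int_{\partial D}\sigma^{1-\ell}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\omega$ be a smooth form on $\R^\nu$ equal to $\Pi^*\omega$ near $\n_{r_0}$. Write $U^*\tilde\omega=F_t+\dd t\wedge G_t$, where $F_t$ and $G_t$ are compactly supported forms on $\R^n$. Then $J_t=\partial_tF_t-\dd G_t$ is the $\dd t$-component of $U^*\dd\tilde\omega$. We have
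\[
|F_t|+|G_t|\lesssim t^{-m}\qquad\text{and}\qquad|J_t|\lesssim t^{-m-1}.
\]
Wherever $U\in\n_{r_0}$, the identities $\dd\omega=0$ and $\omega^{k+1}=0$ give $J_t=0$ and $G_t\wedge F_t^k=0$. In particular, $J$ has compact support in the open half-space. Set
\[
\beta=-\int_0^\infty J_t\,\dd t,\qquad K_t=F_t-\int_0^tJ_{t'}\,\dd t' .
\]
Then $|\beta|\lesssim h^m$, $K_0=u^*\omega$ and $\partial_tK_t=\dd G_t$, so $K_t$ is closed.

For large $t$, the form $F_t$ is closed and $K_t=F_t+\beta$, so $\beta$ is closed. Moreover, $\nabla U(\cdot,t)$ is then supported in $B_{2t}$ and bounded by $C(u)t^{-n-1}$. Hence $\I(K_t)\to\I(\beta)$ as $t\to\infty$. The form $G_t\wedge K_t^k$ vanishes where $th<1$, and elsewhere $|K_t|\lesssim h^m$. By \eqref{eq:variation},
\[
|\deg u-\I(\beta)|\lesssim\int_{\R^n}h^\ell\int_{1/h}^\infty t^{-m}\,\dd t\,\dd x\lesssim\int h^n\lesssim E_s(u).
\]

Finally, let $\gamma(x)=\int_{\sigma(x)}^\infty G_t(x)\,\dd t$ and $K=(u^\sigma)^*\omega=F_\sigma+\dd\sigma\wedge G_\sigma$. Since $J_t(x)=0$ for $t\le\sigma(x)$, we find $\dd\gamma=\beta-K$. Also $|\gamma|\lesssim\sigma^{1-m}$ and $|\beta|+|K|\lesssim\sigma^{-m}$. Stokes' formula, applied to $\gamma\wedge\sum_{i=0}^{k-1}\beta^i\wedge K^{k-1-i}$, gives \eqref{eq:flux}.
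\end{proof}

\subsection{Changing the degree by inserting a tube}
A separate bubble of degree about $R^\ell$ costs about $R^{\ell n/(n+1)}$. Inside a map of large degree, the same change costs only $R^{\ell-1}$.

\begin{proposition}\label{pr:tube}
There are $R_0\ge1$ and $\rho_0\in(0,1)$ with the following property. Let $a$ be admissible, $L=|a|^{1/(n+1)}$ and $R_0\le R\le\rho_0L$. Then there are admissible $a_-<a<a_+$ with
\[
|a_\pm-a|\simeq R^\ell\qquad\text{and}\qquad\#a_\pm\le\#a+CR^{\ell-1}.
\]
\end{proposition}

\begin{proof}
Take a regular $u$ of degree $a$ with $E_s(u)\le\#a+1\lesssim L^n$, and let $\beta$ be given by Lemma~\ref{le:beta}. If $R_0$ is large, then so is $L$, and $|\I(\beta)|\ge L^{n+1}/2$.

\step{Step 1. A scale carrying a large flux.}
We use Hedberg's pointwise argument for Riesz potentials. Let $\Gamma=\beta^k$, $\phi_r=r^{-n}(\nabla\varphi)(\cdot/r)$ and $S=\sup_{x,r}r^\ell|\phi_r*\Gamma(x)|$, where every component of $\phi_r$ is convolved with every coefficient of $\Gamma$. The kernel $\int_0^\infty\phi_r\,\dd r$ is a nonzero multiple of $x/|x|^n$. So the primitive $\dd^*\Delta^{-1}\Gamma$ of $\Gamma$ satisfies
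\[
|\dd^*\Delta^{-1}\Gamma|\lesssim\int_0^\infty\min\{\mathcal M(h^\ell),Sr^{-\ell}\}\,\dd r\lesssim S^{1/\ell}\mathcal M(h^\ell)^{1-1/\ell},
\]
where $\mathcal M$ is the maximal function. H\"older's inequality and the maximal theorem in $L^{n/\ell}$ give
\[
L^{n+1}\lesssim|\I(\beta)|=\Bigl|\int\beta\wedge\dd^*\Delta^{-1}\Gamma\Bigr|\lesssim S^{1/\ell}\|h\|_{L^n}^{m+\ell-1}\lesssim S^{1/\ell}L^n .
\]
Thus $S\gtrsim L^\ell$. After a translation and a dilation of $u$, some coefficient $f$ of $\Gamma$ and some index $i$ satisfy
\[
\Bigl|\int f\,\partial_i\varphi\Bigr|\gtrsim L^\ell,\qquad\|f\|_{L^{n/\ell}}\lesssim L^\ell .
\]
Split the coordinates as $x=(x',x'')\in\R^\ell\times\R^{m-1}$, so that $f$ is the coefficient of $\dd x'$.

\step{Step 2. Choice of a disc.}
Let $\rho=R/L\le\rho_0$, $D_x=x+B_\rho^\ell\times\{0\}$ and $f_\rho(x)=\fint_{D_x}f$. Moving the average onto $\partial_i\varphi$ shows that $|\int(f_\rho-f)\partial_i\varphi|\lesssim\rho L^\ell$. For $\rho_0$ small, we deduce $\int_{B_1}|f_\rho|\gtrsim L^\ell$. Also $\|f_\rho\|_{L^{n/\ell}}\lesssim L^\ell$ with $n/\ell>1$. Therefore $|f_\rho|\simeq L^\ell$ on a subset of $B_1$ of measure $\gtrsim1$.

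The function $\tau_0(x)=\sup\{r\le1/L:\mu_u(B(x,r))\le\eps_0\}$ is $1$-Lipschitz and has a positive infimum. Choose a smooth $1$-Lipschitz $\tau$ with $\tau_0/2\le\tau\le\tau_0$, and note that $\tau\le\rho$. By Fubini's theorem, $|\{\tau_0<r\}|\lesssim r^nE_s(u)\lesssim(rL)^n$ for $r\le1/L$. As $\ell-1<n$, it follows that $\int_{B_2}\tau^{1-\ell}\lesssim L^{\ell-1}$, and so $\int_{B_1}\int_{\partial D_x}\tau^{1-\ell}\,\dd x\lesssim R^{\ell-1}$.

By Chebyshev's inequality, there is a disc $D=D_x$, with boundary $\Sigma$, such that
\begin{equation}\label{eq:disc}
\Bigl|\int_D\beta^k\Bigr|\simeq R^\ell\qquad\text{and}\qquad\int_\Sigma\tau^{1-\ell}\lesssim R^{\ell-1}.
\end{equation}
We move its centre to the origin.

\step{Step 3. Insertion of the tube.}
Define
\[
Y(x)=\frac{100}{\tau(x)}\Bigl(\frac{|x'|^2-\rho^2}{2\rho},\,x''\Bigr)\in\R^m,\qquad T=\{|Y|\le3\},
\]
and let $\xi(x)$ be the point of $\Sigma$ nearest to $x\in T$. Because $\tau\le\rho$ is $1$-Lipschitz, the contraction principle shows that $(\xi,Y)\colon T\to\Sigma\times\overline B{}_3^m$ is a diffeomorphism. On $T$ we have $|x-\xi|\le\tau/8$ and $|\nabla Y|\lesssim1/\tau$. By \eqref{eq:disc},
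\begin{equation}\label{eq:tubesize}
\int_T\tau^{-n}+\int_{D\cap T}\tau^{-\ell}\lesssim R^{\ell-1}.
\end{equation}

Fix $y_0\in\n$ and let $\n'=\n\setminus\{y_0\}$. There are smooth maps $\psi_\pm\colon\n'\times\R^m\to\n$ with
\[
\psi_\pm(y,z)=y\ \text{ for }|z|\ge\tfrac12,\qquad\int_{\R^m}\psi_\pm(y,\cdot)^*\omega=\pm1 .
\]
For $\Sp^m$, rotate a fixed map of degree $\pm1$ by means of an orthonormal frame on $\n'$. For $\CP^k$, take a unit vector field on the open manifold $\n'$. At each $y$ it determines a parametrized projective line through $y$, which we compose with a fixed map to $\CP^1$ of degree $\pm1$.

Let $v=u^{\tau/20}$, so that $|\nabla v|\lesssim1/\tau$. Lemma~\ref{le:position} gives a smooth homotopy $G$ from $v|_\Sigma$ to a map $g$ with $\dist(g,y_0)\gtrsim1$, such that $\tau|\nabla_\xi G|+|\partial_tG|\lesssim1$. Let $\zeta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Put $w_0=v$ outside $T$, and
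\[
w_0(x)=\begin{cases}v\bigl(\xi+\zeta(|Y|-2)(x-\xi)\bigr)&\text{if }2\le|Y|\le3,\\ G\bigl(\xi,\zeta(2-|Y|)\bigr)&\text{if }|Y|\le2.\end{cases}
\]
This map is homotopic to $v$ and equals $g(\xi)$ on $\{|Y|\le1\}$. Let $w_\pm=\psi_\pm(g(\xi),Y)$ on $\{|Y|\le1\}$, and $w_\pm=w_0$ elsewhere. All three maps are smooth, with gradients $\lesssim1/\tau$.

\step{Step 4. The degree.}
Let $\vartheta=\dd\lambda$ be an $m$-form on $\R^m$, supported in $B_{1/2}$, with integral one. The form $\psi_\pm^*\omega-\omega\mp\vartheta$ on $\n'\times B_1^m$ is closed, has compact vertical support, and has zero integral on the fibres. By the Poincar\'e lemma for compact vertical supports \cite[Section 6]{BT}, it has a primitive with compact vertical support. Pulling back by $(g(\xi),Y)$, and writing $K=w_0^*\omega$, we get
\[
w_\pm^*\omega=K\pm Y^*\vartheta+\dd\lambda_\pm ,
\]
where $\lambda_\pm$ is supported in $T$ and $|\lambda_\pm|\lesssim\tau^{1-m}$. By \eqref{eq:variation} and \eqref{eq:tubesize}, the last term changes $\I$ by $O(R^{\ell-1})$. Since $\lambda\wedge\vartheta=0$ on $\R^m$, formula \eqref{eq:variation} also gives
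\[
\I(K\pm Y^*\vartheta)-\I(K)=\pm(k+1)\int Y^*\lambda\wedge K^k=\pm(k+1)\int Y^*\vartheta\wedge\chi ,
\]
where $\chi$ is a compactly supported primitive of $K^k$.

On $\{|Y|\le1\}$, the map $w_0$ factors through the $(\ell-1)$-dimensional sphere $\Sigma$. So $K^k=0$ there and $\chi$ is closed. For a suitable orientation of $D$, the last integral therefore equals $\int_\Sigma\chi=\int_DK^k$. By \eqref{eq:tubesize} and \eqref{eq:flux}, we conclude that
\[
\deg w_\pm=a\pm(k+1)\int_D\beta^k+O(R^{\ell-1}).
\]
If $R_0$ is large, then by \eqref{eq:disc} these two degrees lie on opposite sides of $a$, at distance $\simeq R^\ell$.

\step{Step 5. The energy.}
We now undo the smoothing away from the tube. Let
\[
\sigma=\tfrac1{20}\min\bigl\{\tau,\,(2\tau-8\dist(\cdot,\Sigma))_+\bigr\},\qquad\Omega=\{\sigma>0\}=\{\dist(\cdot,\Sigma)<\tau/4\}.
\]
Then $\sigma$ is $\frac12$-Lipschitz and equals $\tau/20$ on $T$. The map $u_\pm=u^\sigma+(w_\pm-v)$ equals $w_\pm$ on $T$, $u^\sigma$ outside $T$, and $u$ outside $\Omega$. Interpolating between $\sigma$ and $\tau/20$ shows that it is homotopic to $w_\pm$.

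For $x\in\Omega$ we have $\overline B(x,\sigma(x))\subset\Omega$. So Lemma~\ref{le:ext}(2), \eqref{eq:GN} and \eqref{eq:tubesize} give
\[
E_s(u_\pm)-E_s(u)\le2\mu_{u_\pm}(\Omega)\lesssim\mu_{u^\sigma}(\Omega)+E_s(w_\pm-v)\lesssim\mu_u(\Omega)+R^{\ell-1}.
\]
If $x\in\Omega$, the set $\Sigma\cap B(x,\tau(x)/2)$ has measure $\gtrsim\tau(x)^{\ell-1}$. Each of its points $y$ satisfies $\tau(y)\simeq\tau(x)$ and $x\in B(y,\tau(y))$. By Fubini's theorem and \eqref{eq:disc},
\[
\mu_u(\Omega)\lesssim\int_\Sigma\tau(y)^{1-\ell}\mu_u(B(y,\tau(y)))\,\dd y\lesssim R^{\ell-1}.
\]
Hence $E_s(u_\pm)\le\#a+CR^{\ell-1}$.
\end{proof}

\begin{corollary}\label{cor:modulus}
If $a\ne0$ and $b$ are admissible and $|b|\le|a|/2$, then
\[
\#(a+b)\le\#a+C\bigl(|b|^{1-\frac1\ell}+|b|\,|a|^{-\frac1{n+1}}\bigr).
\]
\end{corollary}

\begin{proof}
Assume $b\neq0$ and let $H=|a|^{\ell/(n+1)}$. We move from $a$ towards $a+b$ by repeated use of Proposition~\ref{pr:tube}. When the remaining distance is $r$, we take $R^\ell=c\min\{r,H\}$. For small $c$, the step does not overshoot, and the upper restriction on $R$ holds because the current degree has modulus at least $|a|/2$.

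There are $\lesssim|b|/H$ steps with $r\ge H$, each of cost $\lesssim H^{1-1/\ell}$. Afterwards $r$ decreases geometrically, at a total cost $\lesssim|b|^{1-1/\ell}$. We stop when $R<R_0$. Then $r\lesssim1$, and \eqref{eq:subadd} covers the remaining distance at bounded cost.
\end{proof}

\subsection{Counting the minimizing degrees}

\begin{proof}[Proof of Theorem~\ref{th:density}]
Let $\theta=\frac n{n+1}$. By Corollary~\ref{cor:growth}, the even function $g(d)=\#d/|d|^\theta$ satisfies $g\simeq1$. All degrees below are admissible.

\step{Step 1. Small bubbles have bounded degree.}
There are $\eta\in(0,\frac12)$ and $B\geq1$ such that
\begin{equation}\label{eq:small}
\#(a+b)=\#a+\#b\ \text{ and }\ |b|\le\eta|a|\quad\Longrightarrow\quad|b|\le B .
\end{equation}
Indeed, Corollary~\ref{cor:modulus} gives $|b|^\theta\lesssim|b|^{1-1/\ell}+\eta^{1-\theta}|b|^\theta$, and $1-\frac1\ell<\theta$.

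Let $d>0$ be large. Only finitely many classes have degree $d$, so one of them has least energy $\#d$. Theorem~\ref{th:identity} for this class, together with \eqref{eq:subadd}, gives
\[
d=\sum d_i,\qquad\#d=\sum\#d_i,\qquad d_i\in\mathcal A_s\setminus\{0\},\qquad|d_1|\ge|d_2|\ge\cdots .
\]
By \eqref{eq:subadd}, $\#$ is additive on every subfamily of the $d_i$. From $\sum|d_i|^\theta\lesssim d^\theta$ and $d\le|d_1|^{1-\theta}\sum|d_i|^\theta$, we get $|d_1|\simeq d$. Fix a constant $A\geq1$ with $d/A\le\eta|d_1|\le|d_1|\le Ad$.

Call $d_i$ \emph{small} if $|d_i|\le\eta|d_1|$, and \emph{large} otherwise. By \eqref{eq:small}, each small term has modulus at most $B$, and no sum of small terms has modulus in $(B,\eta|d_1|]$. Since $\eta|d_1|\ge2B$ for large $d$, adding the small terms one at a time shows that their total has modulus at most $B$.

\step{Step 2. Degrees with only one large bubble.}
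Fix $\eps>0$ with $(1+\eps)^2<(1+\eta)^{1-\theta}$. Call $d$ \emph{good} if
\[
g(d)\le(1+\eps)^2g(a)\qquad\text{for all }a\in[d/A,Ad].
\]
Suppose that a good $d$ has two or more large terms, and let $S$ be the sum of their moduli. Then $S\ge d-B$ and $S\ge(1+\eta)|d_1|$. Hence
\[
g(d)d^\theta\ge\sum_{\text{large}}g(d_i)|d_i|^\theta\ge\frac{g(d)}{(1+\eps)^2}\,S|d_1|^{\theta-1}\ge g(d)\frac{(1+\eta)^{1-\theta}}{(1+\eps)^2}(d-B)^\theta ,
\]
which is false for large $d$. So every sufficiently large good $d$ is within distance $B$ of $d_1\in\mathcal A_s$.

\step{Step 3. Long intervals of good degrees.}
Start from any large $a_0$. As long as possible, choose $a_{i+1}\in[a_i/(2A),2Aa_i]$ with $g(a_{i+1})<g(a_i)/(1+\eps)$. Since $g\simeq1$, this stops after a bounded number of steps. We reach $a_*\simeq a_0$ such that $g(a_*)\le(1+\eps)g$ on $[a_*/(2A),2Aa_*]$.

By Corollary~\ref{cor:modulus}, there is $c\in(0,\frac12)$, independent of $a_0$, such that $g(d)\le(1+\eps)g(a_*)$ for $d\in[a_*,(1+c)a_*]$. All these $d$ are good. Given a large $D$, choose $a_0\simeq D$ small enough that $2a_*\le D$. Step 2 then gives $\card(\mathcal A_s\cap[1,D])\gtrsim a_*\gtrsim D$.
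\end{proof}

\appendix
\section{Two explicit constructions}\label{a:explicit}

\subsection{The neck}\label{a:neck}

\begin{proof}[Proof of Proposition~\ref{pr:neck}]
For a matrix $G$ of rank at most two, with singular values $\lambda_1\ge\lambda_2$, put
\[
q=\lambda_1^2+\lambda_2^2,\qquad\zeta=\lambda_1^2-\lambda_2^2,\qquad W_\gamma(G)=\sqrt{q(q^2+\gamma\zeta^2)},\qquad\gamma\in\{0,\tfrac12\}.
\]
Thus $W_0(G)=|G|^3$, while $W_{1/2}$ will approximate the second integrand in \eqref{eq:W}.

\step{Step 1. The energy of a slice.}
Write the elements of $\mathcal D$ as $M=r\diag(\cos\phi,\sin\phi,0)$, with $r>0$ and $0\le\phi\le\frac\pi4$. We parametrize paths by arclength for the metric $r^{-2}\dd r^2+\dd\phi^2$. Then $r'=r\cos\psi$ and $\phi'=\sin\psi$ for some angle $\psi$, and
\[
M'=r\diag(\cos(\phi+\psi),\sin(\phi+\psi),0).
\]
We have $\nabla H(\nabla H)^{\mathsf T}=M(I-\theta\theta^{\mathsf T})M+M'\theta\theta^{\mathsf T}M'$. The nonzero block of this matrix is
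\[
r^2\begin{pmatrix}\cos^2\phi+D\theta_1^2&P\theta_1\theta_2\\P\theta_1\theta_2&\sin^2\phi-D\theta_2^2\end{pmatrix},\qquad
\begin{aligned}D&=-\sin(2\phi+\psi)\sin\psi,\\P&=\cos(2\phi+\psi)\sin\psi .\end{aligned}
\]
On $\Sp^2$, the means of $\theta_1^2$, $\theta_1^4$ and $\theta_1^2\theta_2^2$ are $\frac13$, $\frac15$ and $\frac1{15}$. For $G=\nabla H$ we get
\begin{gather*}
\fint q=r^2,\qquad\fint q^2=r^4\bigl(1+\tfrac4{15}D^2\bigr),\\
\fint\zeta^2=r^4\bigl(\cos^22\phi+\tfrac43D\cos2\phi+\tfrac8{15}D^2+\tfrac4{15}P^2\bigr).
\end{gather*}
Define positive functions $g$ and $\kappa$ of $\phi$ by
\[
g^2=1+\gamma\cos^22\phi,\qquad g^2\kappa^2=\frac{19+8\gamma}{15}-\frac\gamma3\cos^22\phi .
\]
Using $D^2+P^2=\sin^2\psi$ and $gg_\phi=-2\gamma\cos2\phi\sin2\phi$, we find
\begin{align*}
r^{-4}\fint(q^2+\gamma\zeta^2)&\le g^2+\tfrac43\gamma D\cos2\phi+\tfrac{4+8\gamma}{15}\sin^2\psi\\
&=g^2\cos^2\psi+\tfrac23gg_\phi\cos\psi\sin\psi+g^2\kappa^2\sin^2\psi\\
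&\le\bigl(g\cos\psi+\tfrac13g_\phi\sin\psi\bigr)^2+g^2\kappa^2\sin^2\psi .
\end{align*}
The last line equals $r^{-6}|\frac{\dd}{\dd t}\Xi(M)|^2$, where
\[
\Xi(M)=\tfrac13r^3g(\phi)\,e^{i\Theta(\phi)}\in\mathbb C,\qquad\Theta(\phi)=3\int_0^\phi\kappa .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:slice}
\fint_{\Sp^2}W_\gamma(\nabla H)\le\Bigl|\frac{\dd}{\dd t}\Xi(M(t))\Bigr| .
\end{equation}
Note also that $|\Xi(M)|=\frac13W_\gamma(M)$.

\step{Step 2. The opening of the sector.}
The map $\Xi$ sends $\mathcal D$ onto a plane sector of opening $\Theta_*=\Theta(\pi/4)$. If $\gamma=0$, then $\Theta_*=\frac{3\pi}4\sqrt{19/15}<\pi$. If $\gamma=\frac12$, then $\kappa^2=(\frac{23}{15}-\frac x6)/(1+\frac x2)$ is a convex function of $x=\cos^22\phi$, and $x$ has mean $\frac12$ on $[0,\frac\pi4]$. So the mean of $\kappa^2$ is at most
\[
\tfrac12\bigl(\tfrac{23}{15}+\tfrac{41}{45}\bigr)=\tfrac{11}9<\bigl(\tfrac{10}9\bigr)^2,
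\]
and $\Theta_*<\frac{5\pi}6$. In both cases $\Xi$ is a diffeomorphism onto a convex sector without its vertex.

Choose $\lambda$ with $W_\gamma(\lambda A')=W_\gamma(A)$. Let $M$ be the preimage under $\Xi$ of the segment from $\Xi(A)$ to $\Xi(\lambda A')$. This segment has length at most $\frac23W_\gamma(A)\sin(\Theta_*/2)$. By \eqref{eq:slice},
\begin{equation}\label{eq:chord}
\int_{[0,T]\times\Sp^2}W_\gamma(\nabla H)\le\sin(\Theta_*/2)\,|B_1|\bigl(W_\gamma(A)+W_\gamma(\lambda A')\bigr).
\end{equation}
With $\gamma=0$, this proves the proposition for the first integrand.

\step{Step 3. The second integrand.}
In cylindrical coordinates, $W(G)=c\fint_0^{2\pi}(q+\zeta\cos t)^{3/2}\,\dd t$ for an absolute constant $c$. The Cauchy--Schwarz inequality gives $W\le cW_{1/2}$. The binomial coefficients $\binom{3/2}{2j}$ are positive, so $W\ge cq^{3/2}(1+\frac3{16}y)$ with $y=\zeta^2/q^2$. The function $(1+\frac y2)/(1+\frac3{16}y)^2$ increases on $[0,1]$, up to the value $\frac{384}{361}$. Hence
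\[
W\le cW_{1/2}\le\sqrt{384/361}\;W .
\]
The conclusion follows from \eqref{eq:chord} with $\gamma=\frac12$, because
\[
\frac{384}{361}\sin^2\frac{5\pi}{12}=\frac{96(2+\sqrt3)}{361}<\frac{360}{361}.\qedhere
\]
\end{proof}

\subsection{General position at a variable scale}
The next lemma is a variant of the Federer--Fleming deformation argument.

\begin{lemma}\label{le:position}
Let $\dim\n=\ell$ and $y_0\in\n$. Let $\Sigma$ be a round $(\ell-1)$-sphere of radius $\rho$, let $\tau\colon\Sigma\to(0,\rho]$ be $1$-Lipschitz, and let $g_0\colon\Sigma\to\n$ be smooth with $|\nabla g_0|\le C_0/\tau$. There is a smooth homotopy $G\colon\Sigma\times[0,1]\to\n$ from $g_0$ to a map $g$ such that
\[
\tau|\nabla_\xi G|+|\partial_tG|\le C\qquad\text{and}\qquad\dist(g,y_0)\ge1/C,
\]
where $C$ depends only on $C_0$, $\n$ and $y_0$.
\end{lemma}

\begin{proof}
Identify a neighbourhood of $y_0$ with $B_4\subset\R^\ell$, so that $y_0=0$. For $|z|\le1$, let $\Phi_z$ be the time one flow on $\n$ of the field $-\chi z$, where $\chi\in C_c^\infty(B_4,[0,1])$ equals $1$ on $B_3$.

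By Vitali's lemma, $\Sigma$ is covered by finitely many balls $B=\Sigma\cap B(\xi_B,\tau(\xi_B)/4)$ whose concentric balls of one fifth of the radius are disjoint. If two doubled balls $2B$ meet, their radii differ by a factor of at most $3$. So the doubled balls split into a bounded number $I$ of families, each consisting of disjoint balls. Take cut-off functions $\chi_B$ supported in $2B$, equal to $1$ on $B$, with $|\nabla\chi_B|\lesssim1/\tau$.

Set $\delta_0=1$. We construct maps $g_i$ and constants $0<\delta_i\le\delta_{i-1}/2$ such that $|\nabla g_i|\le C_i/\tau$ and $g_i$ omits $B_{\delta_i}$ on the balls $B$ of the first $i$ families. Let $B$ belong to the $i$th family. For small $\delta$, the set $g_{i-1}(B)$ is covered by $C(C_{i-1})\delta^{1-\ell}$ balls of radius $\delta$, whose total volume is $O(\delta)$. So if $\delta_i$ is small in terms of $C_{i-1}$ and $\delta_{i-1}$, there is $z_B$ with $|z_B|<\delta_{i-1}/2$ such that $B(z_B,\delta_i)$ misses $g_{i-1}(B)$.

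Put $g_i(\xi)=\Phi_{\chi_B(\xi)z_B}(g_{i-1}(\xi))$ on each such $2B$, and $g_i=g_{i-1}$ elsewhere. Then $g_i$ omits $B_{\delta_i}$ on $B$. Points move by less than $\delta_{i-1}/2$, so $g_i$ also omits $B_{\delta_i}$ on the balls of the earlier families. Replacing $z_B$ by $tz_B$ gives a homotopy from $g_{i-1}$ to $g_i$. We take $g=g_I$ and concatenate these $I$ homotopies smoothly.
\end{proof}

\end{document}
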